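\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint,geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\II}{\mathcal I}
\newcommand{\GG}{\mathcal G}
\newcommand{\wt}{\widetilde}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\Stop}{\mathrm{Stop}}
\newcommand{\Next}{\mathrm{Next}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\haj}{Haj{\l}asz}

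\begin{document}

\title[The exact range of solvability]{The exact range of solvability of the regularity problem in rough domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the regularity problem with \haj-Sobolev data for a real divergence form elliptic operator $\LL$ in a corkscrew open set $\Omega\subset\R^{n+1}$, $n\ge2$, with $n$-Ahlfors regular boundary. If the problem is solvable for one exponent $p\in(0,\infty)$, we prove that the set of all such exponents is exactly an open interval $(p_-,p_+)$, whose endpoints are given by the boundary H\"older exponent of $\LL^*$ and by the Dirichlet problem for $\LL^*$. In that case $\partial\Omega$ is uniformly rectifiable, and $p_+>1$ whenever $\Omega$ satisfies the weak local John condition. For the Laplacian in bounded sets, it follows that solvability for some $p>0$ characterizes uniform rectifiability. We also construct an operator in the half-space whose Dirichlet problem is solvable for every $p>1$ and whose regularity problem is solvable for no $p>0$.
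\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the set of exponents for which the regularity problem is solvable in a rough domain. Gallegos, Mourgoglou, and Tolsa \cite[Theorem 1.3]{GMT} proved that solvability for some $p>1$ implies solvability for all exponents in $(1-\epsilon,p)$, for a small $\epsilon>0$. Here we start from an arbitrary exponent $p>0$, find the whole range of solvability, and show what solvability says about the boundary.

\subsection{Definitions}
Throughout, $n\geq2$ and $\Omega\subset\R^{n+1}$ is an open set, possibly disconnected or unbounded. We write
\[
E=\partial\Omega,\qquad d_E=\diam E,\qquad \sigma=\mathcal H^n|_E,\qquad \delta(x)=\dist(x,E),
\]
and $\hat x$ denotes a point of $E$ nearest to $x$. We always make two assumptions, for all $\xi\in E$ and all finite $0<r\le 2d_E$. First, $E$ is \emph{$n$-Ahlfors regular}: $\sigma(B(\xi,r))\approx r^n$. Second, $\Omega$ satisfies the \emph{corkscrew condition}: $B(\xi,r)\cap\Omega$ contains a ball of radius $cr$. The \emph{exterior case} is the one in which $\Omega$ is unbounded and $E$ is bounded.

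The set $E$ is \emph{uniformly rectifiable} if a fixed proportion of each $E\cap B(\xi,r)$ lies in the image of an $n$-dimensional ball of radius $r$ under a Lipschitz map with uniformly bounded constant. The \emph{weak local John condition} asks for constants $C,c>0$ such that, for each $x\in\Omega$, a proportion $c$ of the points $\xi\in E\cap B(x,C\delta(x))$ can be joined to $x$ by a path in $\overline\Omega$ of length at most $C|x-\xi|$ along which $\delta(y)\ge c|y-\xi|$.

Let $\LL=\operatorname{div}A\nabla$, where $A$ is real, bounded, measurable and uniformly elliptic, and let $\LL^*=\operatorname{div}A^T\nabla$. Their elliptic measures are $\omega^x$ and $\omega_*^x$, and $u_f(x)=\int f\,d\omega^x$. With $\gamma(\xi)=\{y\in\Omega:|y-\xi|<2\delta(y)\}$, put
\[
Nv(\xi)=\sup_{\gamma(\xi)}|v|,\qquad \wt Nv(\xi)=\sup_{y\in\gamma(\xi)}\Big(\fint_{B(y,\delta(y)/4)}|v|^2\Big)^{1/2}.
\]
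A \emph{\haj\ gradient} of $f:E\to\R$ is a function $g\geq0$ such that
\begin{equation}\label{eq:haj}
|f(\xi)-f(\zeta)|\le|\xi-\zeta|\,(g(\xi)+g(\zeta))\quad\text{for $\sigma$-a.e.\ }\xi,\zeta\in E.
\end{equation}
We let $\|f\|_{1,p}$ be the infimum of $\|g\|_{L^p(\sigma)}$ over such $g$, to which we add $d_E^{-1}\|f\|_{L^p(\sigma)}$ in the exterior case. As in \cite{GMT}:
\begin{itemize}
\item $(D_p^\LL)$ is solvable if $\|Nu_f\|_{L^p(\sigma)}\lesssim\|f\|_{L^p(\sigma)}$ for all $f\in C_c(E)$;
\item $(R_p^\LL)$ is solvable if $\|\wt N(\nabla u_f)\|_{L^p(\sigma)}\lesssim\|f\|_{1,p}$ for all $f\in\Lip_c(E)$.
\end{itemize}
Our object of study is
\[
\II(\LL)=\{p\in(0,\infty):(R_p^\LL)\text{ is solvable}\}.
\]

Let $\alpha_*$ be the supremum of the $\alpha>0$ such that
\begin{equation}\label{eq:holder}
\sup_{B(\xi,r)\cap\Omega}|w|\le C_\alpha\Big(\frac rR\Big)^{\alpha}\sup_{B(\xi,R)\cap\Omega}|w|,\qquad \xi\in E,\quad 0<r\le R\le d_E,
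\end{equation}
for every solution of $\LL^*w=0$ in $B(\xi,R)\cap\Omega$ that vanishes continuously on $B(\xi,R)\cap E$. With $q'=q/(q-1)$, define
\[
p_-=\frac n{n+\alpha_*},\qquad p_+=\sup\big(\{1\}\cup\{q\in(1,\infty):(D^{\LL^*}_{q'})\text{ is solvable}\}\big).
\]
By Lemma \ref{lem:decay} below, $\frac n{n+1}\le p_-<1\le p_+$.

Finally, an \emph{atom} for a ball $B=B(\xi,r)$, with $\xi\in E$ and $r\le2d_E$, is a $1$-Lipschitz function $a:E\to[-r,r]$ vanishing outside $B$. Since $\chi_B$ is a \haj\ gradient of $a$, we have $\|a\|_{1,p}\lesssim r^{n/p}$.

\subsection{Main results}

\begin{theorem}[The range of solvability]\label{thm:range}
The following are equivalent.
\begin{enumerate}
\item[(a)] $(R_p^\LL)$ is solvable for some $p\in(0,\infty)$.
\item[(b)] $\|\wt N(\nabla u_f)\|_{L^{1,\infty}(\sigma)}\lesssim\|f\|_{1,1}$ for all $f\in\Lip_c(E)$.
\item[(c)] For each $\eta>0$ there is $t>0$ such that $\sigma(\{\wt N(\nabla u_a)>t\})\le\eta r^n$ whenever $a$ is an atom for a ball of radius $r$.
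\item[(d)] $\II(\LL)=(p_-,p_+)$.
\end{enumerate}
They imply the one-sided Rellich inequality
\begin{equation}\label{eq:rellich}
\Big|\int_\Omega A\nabla u_f\cdot\nabla h\,dx\Big|\le C\|f\|_{1,1}\sup_E|h|,\qquad f\in\Lip_c(E),\ h\in\Lip_c(\R^{n+1}).
\end{equation}
\end{theorem}

Thus $\II(\LL)$ is either empty or equal to $(p_-,p_+)$, and neither endpoint ever belongs to it. The next result restricts the sets in which it can be nonempty.

\begin{theorem}[Solvability implies uniform rectifiability]\label{thm:UR}
If \eqref{eq:rellich} holds for some operator $\LL$, then $E$ is uniformly rectifiable. In particular, this is so if $(R_p^\LL)$ is solvable for some $\LL$ and some $p>0$.
\end{theorem}

Under a weak connectivity assumption, solvability also extrapolates upwards across $p=1$.

\begin{theorem}[Extrapolation from below the endpoint]\label{thm:john}
Let $\Omega$ satisfy the weak local John condition. If $(R_p^\LL)$ is solvable for some $p>0$, then $p_+>1$. Hence $(R_q^\LL)$ and $(D_{q'}^{\LL^*})$ are solvable for some $q>1$.
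\end{theorem}

For the Laplacian in a bounded $\Omega$, Gallegos \cite[Theorem 1.6]{G} showed that uniform rectifiability implies (b). By \cite[Theorem 1.1]{AHMMT}, $p_+>1$ if and only if $E$ is uniformly rectifiable and $\Omega$ satisfies the weak local John condition. Combining these facts with Theorems \ref{thm:range} and \ref{thm:UR} gives a complete description.

\begin{corollary}\label{cor:laplace}
Let $\Omega$ be bounded. Then $\II(\Delta)\ne\varnothing$ if and only if $E$ is uniformly rectifiable. In that case $\II(\Delta)=(p_-,p_+)$ with $p_+>1$ if $\Omega$ satisfies the weak local John condition, and $\II(\Delta)=(p_-,1)$ if it does not.
\end{corollary}

In particular, the geometric hypothesis of Theorem \ref{thm:john} cannot be weakened. For general operators, smoothness of the boundary and solvability of the Dirichlet problem do not rule out the empty alternative.

\begin{proposition}\label{prop:example}
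In $\R^{n+1}_+$ there are operators with $A=\operatorname{diag}(a,1,\dots,1)$, where $a$ is smooth and $\|a-1\|_\infty$ is arbitrarily small, such that $(D_q^{\LL^*})$ is solvable for every $q\in(1,\infty)$ and $\II(\LL)=\varnothing$.
\end{proposition}

\begin{remark}
We do not prove that $1\in\II(\LL)$ forces the weak local John condition for a general $\LL$. Nor do we characterize the coefficients for which $\II(\LL)\neq\varnothing$.
\end{remark}

\subsection{Historical remarks}
In Lipschitz domains, extrapolation to Hardy-Sobolev data goes back to Dahlberg and Kenig \cite{DK}, and was developed for general operators by Kenig and Pipher \cite{KP1} and by Dindo\v s and Kirsch \cite{DiK}. For symmetric operators in those domains, Shen \cite{S} proved that if $(D_{p'})$ is solvable, then either $(R_p)$ is solvable or no $(R_q)$ with $q>1$ is. De Giorgi exponents govern the extrapolation below $1$ obtained by Auscher and Mourgoglou \cite{AM} in the half-space. They also appear in the work of Barton, Mayboroda, and Pacati \cite{BMP} on data of smoothness less than one.

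Mourgoglou and Tolsa \cite{MT} introduced the \haj-Sobolev formulation in corkscrew domains. Besides the theorem quoted above, \cite{GMT} shows that $(R_1^\LL)$ implies $(R_q^\LL)$ for some $q>1$. Gallegos \cite{G} then proved (b), \eqref{eq:rellich}, and solvability in some interval $(1-\epsilon,1)$ for the Laplacian in bounded sets with uniformly rectifiable boundary. Conversely, he deduced from \eqref{eq:rellich} the weak-no-boxes condition, which gives uniform rectifiability in the plane. Theorem \ref{thm:UR} provides this converse for $n\geq2$ and all operators.

Merlo \cite{M} recently proved the WALA conjecture of David and Semmes. In that paper he announces joint work with Mourgoglou in which $(R_1^\LL)$ is shown to imply uniform rectifiability, along with a qualitative version. The hypothesis of Theorem \ref{thm:UR} is strictly weaker than $(R_1^\LL)$, since for the Laplacian it does not imply any connectivity.

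Whether the Dirichlet problem controls the regularity problem was asked in \cite{KP2}. A counterexample in the complement of the four-corners Cantor set is given in \cite{G}. We have not found one in the literature for a smooth domain.

\subsection{Strategy of the proofs}
The main step in Theorem \ref{thm:range} is to deduce from (c) that the averages of $|\nabla u_a|$ are dominated by those of a single measure on $E$. The measure is built by a recursion based on the localization argument of \cite{KP1,GMT}. That $p_-$ is sharp and not attained follows from a submultiplicativity property of elliptic measure.

The proof of Theorem \ref{thm:UR} borrows two ideas. The use of Khintchine's inequality to contradict \eqref{eq:rellich} is from \cite{G}. From \cite{M} we take the scheme of working in a tall tower of cubes which lack invariance in fixed directions, and of cancelling derivatives in those directions before perturbing again. In \cite{M} the cancellation is done with curves and width functions. We do it instead by averaging test functions over many generations and applying a martingale inequality.

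Theorem \ref{thm:john} combines random signs with a stopping time on the density of elliptic measure, in the spirit of \cite{GaMT}, inside the chord-arc subdomains of \cite{AHMMT}.

\subsection{Organization of the paper}
Section \ref{sec:prelim} collects the tools. Theorems \ref{thm:range}, \ref{thm:UR} and \ref{thm:john} are proved in Sections \ref{sec:range}, \ref{sec:UR} and \ref{sec:john} respectively, and Proposition \ref{prop:example} in Section \ref{sec:example}.

\section{Preliminaries}\label{sec:prelim}

Constants may depend on $n$, on the Ahlfors regularity, corkscrew and ellipticity constants, on the exponents, and on the constants in the hypothesis at hand. Suprema, oscillations and Lebesgue integrals of a solution over a set are taken over the part of that set where the solution is defined. We write $\MM$ for the uncentered Hardy-Littlewood maximal operator on $(E,\sigma)$. For $\xi\in E$ and $\rho>0$, set
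\[
\Theta_f(\xi,\rho)=\frac1\rho\osc_{B(\xi,\rho)}u_f,\qquad D_f(\xi,\rho)=\frac1{\rho^{n+1}}\int_{B(\xi,\rho)}|\nabla u_f|\,dx,\qquad Tf(\xi)=\sup_{\rho>0}D_f(\xi,\rho).
\]

\subsection{Elliptic estimates}
The facts in this subsection are standard; see \cite[Section 2]{GMT}, \cite[Section 2]{MPT} and \cite[Section 2]{AGMT}. We use the interior estimates of Caccioppoli, De Giorgi-Nash-Moser and Harnack freely.

If $f$ is the restriction of $F\in\Lip_c(\R^{n+1})$, then $u_f$ is the variational solution, so
\begin{equation}\label{eq:energy}
\int_\Omega A\nabla u_f\cdot\nabla F\approx\int_\Omega|\nabla u_f|^2\lesssim\int_\Omega|\nabla F|^2 .
\end{equation}
The interior reverse H\"older inequality for gradients and the boundary Caccioppoli inequality give
\begin{equation}\label{eq:cacc}
\wt N(\nabla u_f)\lesssim Tf,\qquad D_f(\xi,\rho)\lesssim\Theta_f(\xi,2\rho)+\Lip f.
\end{equation}
Let $B=B(\xi,r)$ with $\xi\in E$ and $r\le d_E$. There is $\alpha_0\in(0,1)$ such that solutions in $B\cap\Omega$ which are continuous up to $E$ satisfy
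\begin{equation}\label{eq:osc}
\osc_{B(\xi,\rho)}u\le C(\rho/r)^{\alpha_0}\osc_Bu+\osc_{B\cap E}u,\qquad 0<\rho\le r.
\end{equation}
If a solution $w$ in $2B\cap\Omega$ vanishes on $2B\cap E$, the Caccioppoli, Moser and Poincar\'e inequalities give
\begin{equation}\label{eq:vanish}
\int_B|\nabla w|\lesssim r^n\sup_{2B}|w|,\qquad r^n\sup_B|w|\lesssim\int_{2B}|\nabla w|.
\end{equation}
Bourgain's estimate says that $\omega^x(2B)\gtrsim1$ for $x\in\overline B\cap\Omega$. The Green function $G(x,y)$ solves the equation for $\LL$ in $x$ and for $\LL^*$ in $y$. It satisfies $G(x,y)\lesssim|x-y|^{1-n}$ and
\begin{align}
G(x,y)&\lesssim r^{1-n}\omega_*^y(4B),&&x\in B\cap\Omega,\ y\in\Omega\setminus2B,\label{eq:green1}\\
\omega^x(B)&\lesssim r^{n-1}\sup_{4B}G(x,\cdot),&&x\in\Omega\setminus8B.\label{eq:green2}
\end{align}

\subsection{Localization and decay of elliptic measure}
Call $q\in[1,\infty)$ \emph{admissible} if $q=1$ or $(D_{q'}^{\LL^*})$ is solvable. For a measure $\mu\geq0$ on $E$, let $\|\mu\|_1$ be its mass. For $q>1$, let $\|\mu\|_q$ be the $L^q(\sigma)$ norm of its density, or $\infty$ if it has none. The next lemma is a pointwise form of the argument in \cite[Theorem 5.1]{GMT}.

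\begin{lemma}\label{lem:loc}
For each ball $B$ centered on $E$ with radius $r\le d_E$ there is a measure $\nu_B$ on $E\cap2B$ with the following properties. For every admissible $q$, $\|\nu_B\|_q\lesssim r^{n/q}$. If $\LL w=0$ in $8B\cap\Omega$ and $w$ vanishes continuously on $8B\cap E$, then
\[
\frac1\rho\sup_{B(\xi,\rho)}|w|\lesssim\frac{\sup_{8B}|w|}{r}\,\frac{\nu_B(B(\xi,4\rho))}{\rho^n},\qquad\xi\in E\cap B,\quad0<\rho\le r/4.
\]
\end{lemma}

\begin{proof}
Let $\nu_B$ be the restriction to $2B$ of $r^{-1}\int_{\Omega\cap7B\setminus3B}\omega_*^y\,dy$. Its mass is $O(r^n)$. If $q>1$ is admissible, $0\le\phi\in C_c(E)$ and $v(y)=\int\phi\,d\omega_*^y$, then Fubini's theorem gives
\[
\int\phi\,d\nu_B\le\frac1r\int_{7B}v\,dy\lesssim\int_{CB}Nv\,d\sigma\lesssim r^{n/q}\|\phi\|_{L^{q'}(\sigma)}.
\]
This proves the bound for $\|\nu_B\|_q$.

Take $\chi\in C_c^\infty(5B)$ with $\chi=1$ on $4B$ and $|\nabla\chi|\lesssim1/r$. For $x\in2B\cap\Omega$, the Green representation of $w\chi$ and the equation for $w$ give
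\[
w(x)=\int w\,A\nabla\chi\cdot\nabla_yG(x,y)\,dy-\int G(x,y)\,A\nabla w\cdot\nabla\chi\,dy.
\]
The Caccioppoli and Moser inequalities in the annulus yield
\[
|w(x)|\lesssim r^{-2}\sup_{8B}|w|\int_{7B\setminus3B}G(x,y)\,dy.
\]
Now apply \eqref{eq:green1} to $B(\xi,\rho)$.
\end{proof}

\begin{lemma}\label{lem:decay}
For $\alpha>0$, the estimate \eqref{eq:holder} is equivalent to
\begin{equation}\label{eq:decay}
\omega^x(B(\xi,r))\lesssim(r/R)^{n-1+\alpha},\qquad\xi\in E,\quad0<r\le R\le d_E,\quad|x-\xi|\ge R.
\end{equation}
Moreover, $0<\alpha_*\le1$.
\end{lemma}

\begin{proof}
We may assume $r\le R/32$. Applying \eqref{eq:holder} to $G(x,\cdot)$ in $B(\xi,R/2)$ and using \eqref{eq:green2} gives \eqref{eq:decay}. Conversely, apply Lemma \ref{lem:loc} to $\LL^*$ and $B=B(\xi,R/8)$. The measure $\nu_B$ is then an average of the $\omega^y$, and \eqref{eq:decay} gives $\nu_B(B(\xi,4r))\lesssim R^n(r/R)^{n-1+\alpha}$. This yields \eqref{eq:holder}.

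By \eqref{eq:osc}, $\alpha_*>0$. Fix $x\in\Omega$ with $\delta(x)<d_E/2$, and cover $E\cap B(\hat x,2\delta(x))$ by $O((\delta(x)/r)^n)$ balls of radius $r$ centered on $E$. Bourgain's estimate and \eqref{eq:decay} give $1\lesssim(r/\delta(x))^{\alpha-1}$ for all small $r$. Hence $\alpha\le1$.
\end{proof}

\subsection{Atomic decomposition}
We need the following version, valid for all exponents, of the decomposition in \cite[Section 3]{GMT}.

\begin{lemma}\label{lem:atoms}
Let $0<p<\infty$ and $f\in\Lip_c(E)$. There are numbers $\lambda_i\geq0$ and atoms $a_i$ for balls $B_i$ such that $D_f\le\sum_i\lambda_iD_{a_i}$ and
\[
\sum_i\lambda_i^p\sigma(B_i)+\Big\|\sum_i\lambda_i\chi_{B_i}\Big\|_{L^p(\sigma)}^p\lesssim\|f\|_{1,p}^p.
\]
\end{lemma}

\begin{proof}
Let $g\in L^p(\sigma)$ be a \haj\ gradient of $f$, to which we add $|f|/d_E$ in the exterior case. We may assume $g\ne0$. The function $g_*=(\MM(g^{p/2}))^{2/p}$ is lower semicontinuous, has a positive lower bound on each bounded set, and satisfies $\|g_*\|_p\lesssim\|g\|_p$. Each ball around $\xi$ contains a set of positive measure on which $g\le g_*(\xi)$. Since $f$ is continuous, $g_*$ satisfies \eqref{eq:haj} at all pairs of points.

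If $E$ is unbounded, take a ball $B\supset\supp f$ centered on $E$ and a fixed dilate $B'\supset2B$ with $\sigma(B'\setminus B)\approx\sigma(B')$. Comparing $\xi\in B$ with points of $B'\setminus B$ where $g\lesssim g_*(\xi)$ gives $|f(\xi)|\lesssim r(B)g_*(\xi)$. In this case we replace $g_*$ by $Cg_*\chi_{B'}$, which still satisfies \eqref{eq:haj} everywhere.

Let $U_k=\{g_*>2^k\}$. When $U_k\ne E$, let $f_k$ be a $2^{k+1}$-Lipschitz extension of $f|_{E\setminus U_k}$, with $f_k=f$ for large $k$. Then $|f_{k+1}-f_k|\lesssim2^k\dist(\cdot,E\setminus U_k)$. A Whitney partition of unity on $U_k$ writes $f_{k+1}-f_k$ as $C2^k$ times a uniformly convergent sum of atoms, whose balls satisfy $\sum\chi_{B_i}\lesssim\chi_{U_k}$ on $E$.

If $E$ is unbounded, we can take $f_k=0$ for very negative $k$. Otherwise, let $k_0$ be the least index with $U_{k_0}\ne E$, and pick $\xi\in E\setminus U_{k_0}$. Then $f_{k_0}-f(\xi)$ is $2^{k_0+1}$ times an atom for $B(\xi,2d_E)$, and $U_{k_0-1}=E$. If $\Omega$ is bounded, the constant $f(\xi)$ does not affect $\nabla u_f$. In the exterior case $|f(\xi)|\le2^{k_0}d_E$, so $f_{k_0}$ itself is such a multiple of an atom.

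Uniform convergence of the data gives $L^2_{\rm loc}(\Omega)$ convergence of the gradients of the solutions, so $D_f\le\sum\lambda_iD_{a_i}$. The two bounds follow from $\sum_k2^{kp}\sigma(U_k)\lesssim\|g_*\|_p^p$ and $\sum_k2^k\chi_{U_k}\lesssim g_*$.
\end{proof}

\section{Extrapolation of solvability of the regularity problem}\label{sec:range}

\subsection{Oscillation estimates}
The first lemma recovers the oscillation of a solution from $\wt N(\nabla u)$ without using connectivity.

\begin{lemma}\label{lem:osc}
Let $u=u_f$, $\xi\in E$, $0<R\le d_E$ and $0<\epsilon<1$. Then
\[
\osc_{B(\xi,R)}u\lesssim\epsilon^{\alpha_0}\osc_{B(\xi,3R)}u+\osc_{E\cap B(\xi,3R)}f+R\sup_{\zeta\in E\cap B(\xi,2R)}\ \inf_{E\cap B(\zeta,\epsilon R)}\wt N(\nabla u).
\]
\end{lemma}

\begin{proof}
Let $x\in B(\xi,R)\cap\Omega$, so that $\hat x\in B(\xi,2R)$. Let $x'$ be the point of the segment $[\hat x,x]$ at distance $\min(\delta(x),\epsilon R)$ from $\hat x$. By \eqref{eq:osc} in $B(\hat x,R)$, the first two terms control $|u(x')-f(\hat x)|$.

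If $x'\ne x$, every $y\in[x',x]$ has $\delta(y)=|y-\hat x|\ge\epsilon R$. Hence $y\in\gamma(\zeta')$ for all $\zeta'\in E\cap B(\hat x,\epsilon R)$, and interior estimates give $\osc_{B(y,\delta(y)/8)}u\lesssim\delta(y)\wt N(\nabla u)(\zeta')$. Summing a geometric series along the segment, we get $|u(x)-u(x')|\lesssim R\wt N(\nabla u)(\zeta')$.
\end{proof}

\begin{lemma}\label{lem:small}
Assume (c). For each $\eta>0$ there is $t\geq1$ such that, for every atom $a$ for a ball of radius $r$,
\[
\sigma\Big(\Big\{\xi\in E:\sup_{\rho>0}\Theta_a(\xi,\rho)>t\Big\}\Big)\le\eta r^n.
\]
\end{lemma}

\begin{proof}
Let $V=\{\wt N(\nabla u_a)>t_0\}$. If $\MM\chi_V(\xi)<c\epsilon^n$, none of the sets $E\cap B(\zeta,\epsilon R)$ in Lemma \ref{lem:osc} is contained in $V$. For a small fixed $\epsilon$ we then have
\[
\Theta_a(\xi,R)\le\tfrac12\Theta_a(\xi,3R)+C(1+t_0),\qquad R\le d_E.
\]
Also $\Theta_a(\xi,R)\le2r/R$ for all $R$, and this is at most $4$ when $R>d_E$. Iterating gives $\sup_R\Theta_a(\xi,R)\lesssim1+t_0$. The excluded points have measure at most $C\sigma(V)$, which is less than $\eta r^n$ for large $t_0$.
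\end{proof}

\subsection{Domination by a measure}

\begin{proposition}\label{prop:local}
Assume (c), and let $q$ be admissible. For each atom $a$ for a ball $B$ of radius $r$ there is a measure $\mu$ on $E\cap\overline{6B}$ with $\|\mu\|_q\lesssim r^{n/q}$ such that
\begin{equation}\label{eq:local}
\Theta_a(\xi,\rho)\le\rho^{-n}\mu\big(\overline B(\xi,4\rho)\big),\qquad\xi\in E\cap4B,\quad0<\rho\le r.
\end{equation}
\end{proposition}

\begin{proof}
Let $K_m$ be the infimum of the constants $K$ such that every atom admits a measure on $E\cap\overline{6B}$ with $\|\mu\|_q\le Kr^{n/q}$ satisfying \eqref{eq:local} for $2^{-m}r\le\rho\le r$. It is finite, because $\Theta_a\le2^{m+1}$ in that range and we can use a multiple of $\sigma|_{5B}$. It suffices to bound $K_m$ uniformly in $m$ and take a weak limit.

Let $\eta$ be small, take $t$ from Lemma \ref{lem:small}, and let $U=\{\sup_\rho\Theta_a(\cdot,\rho)>t\}$. This set is open in $E$. Since $\sigma(U)\le\eta r^n$, the function $d(\xi)=\dist(\xi,E\setminus U)$ is at most $r$. Choose balls $B_i=B(\xi_i,r_i)$, with $\xi_i\in U\cap4B$ and $r_i=d(\xi_i)/200$, which cover $U\cap4B$ and are such that the $\frac15B_i$ are disjoint. The sets $E\cap100B_i$ lie in $U$ and have bounded overlap, so $\sum r_i^n\lesssim\eta r^n$. Since $B_i$ is within $Cr_i$ of $E\setminus U$, we have $\osc_{8B_i}u_a\lesssim tr_i$.

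Let $\chi_i:\R^{n+1}\to[0,1]$ be $r_i^{-1}$-Lipschitz, equal to $1$ on $8B_i$ and to $0$ outside $9B_i$. Then $a_i=\frac1{10}(a-a(\xi_i))\chi_i$ is an atom for $9B_i$. The solution
\[
w_i=u_a-a(\xi_i)-10u_{a_i}
\]
vanishes on $E\cap8B_i$ and satisfies $\sup_{8B_i}|w_i|\lesssim tr_i$. Let $\mu_i$ be a measure for $a_i$ as in the definition of $K_m$, with $\|\mu_i\|_q\lesssim K_mr_i^{n/q}$. Define
\[
\mu=Ct\,\sigma|_{5B}+\sum_i\big(10\mu_i+Ct\,\nu_{B_i}\big).
\]
This measure is supported in $\overline{6B}$.

Take $\xi\in E\cap4B$ and $2^{-m}r\le\rho\le r$. If $\xi\notin U$, or if $\xi\in B_i$ and $\rho>r_i/4$, then $d(\xi)\lesssim\rho$. Hence $\Theta_a(\xi,\rho)\lesssim t$, and the first term of $\mu$ gives \eqref{eq:local}. Otherwise $\xi\in B_i$ and $2^{-m}\cdot9r_i\le\rho\le r_i/4$ for some $i$. Then \eqref{eq:local} follows from the choice of $\mu_i$ and from Lemma \ref{lem:loc} applied to $w_i$.

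Finally, bounded overlap gives
\[
\|\mu\|_q\le Ctr^{n/q}+C(K_m+t)\Big(\sum_ir_i^n\Big)^{1/q}\le\big(Ct+C\eta^{1/q}K_m\big)r^{n/q},
\]
with $C$ independent of $\eta$ and $m$. Choosing $C\eta^{1/q}\le1/2$, we obtain $K_m\le2Ct$.
\end{proof}

\begin{proposition}\label{prop:global}
Assume (c), let $q$ be admissible, and let $0<\alpha<\alpha_*$. Let $a$ be an atom for $B=B(\xi_0,r)$. Put $E_0=E\cap4B$ and $E_j=E\cap2^{j+2}B\setminus2^{j+1}B$ for $j\ge1$. For each nonempty $E_j$ there is a measure $\mu_j$ on $E$ with $\|\mu_j\|_q\lesssim(2^jr)^{n/q}$ and
\begin{equation}\label{eq:global}
D_a(\xi,\rho)\le2^{-j(n+\alpha)}\frac{\mu_j(B(\xi,9\rho))}{\sigma(B(\xi,\rho))},\qquad\xi\in E_j,\quad\rho>0.
\end{equation}
\end{proposition}

\begin{proof}
Write $R=2^jr$, and note that $R\le2d_E$. By Lemma \ref{lem:decay},
\begin{equation}\label{eq:far}
|u_a(x)|\le r\,\omega^x(B)\lesssim r\Big(\frac r{\min(|x-\xi_0|,d_E)}\Big)^{n-1+\alpha}.
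\end{equation}

Suppose that $\rho\ge R/100$, and let $\rho'=\min(\rho,d_E)$. We integrate $|\nabla u_a|$ over $B(\xi_0,C\rho)$, using \eqref{eq:cacc} on $2B$, and Caccioppoli's inequality with \eqref{eq:far} on the dyadic annuli. As $\alpha<1$, the outermost annulus dominates the sum, and
\[
D_a(\xi,\rho)\lesssim(r/\rho')^{n+\alpha}\lesssim2^{-j(n+\alpha)}(R/\rho')^n.
\]
Thus a constant multiple of $\sigma|_{2^{j+3}B}$ satisfies \eqref{eq:global} for these $\rho$.

Suppose that $\rho<R/100$. If $j=0$, by \eqref{eq:cacc} it is enough to add a multiple of the measure of Proposition \ref{prop:local}. If $j\ge1$, cover $E_j$ by boundedly many balls $B'$ of radius $R/8$ centered on $E_j$. The function $u_a$ vanishes on $E\cap8B'$, and $\sup_{8B'}|u_a|\lesssim2^{-j(n+\alpha)}R$ by \eqref{eq:far}. By \eqref{eq:vanish} and Lemma \ref{lem:loc}, it is enough to add multiples of the measures $\nu_{B'}$.
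\end{proof}

\subsection{The lower endpoint}

\begin{proposition}\label{prop:lower}
If $0<p<1$ and $(R_p^\LL)$ is solvable, then $p>p_-$.
\end{proposition}

\begin{proof}
Let $\beta=n/p-1>n-1$ and fix $\xi_0\in E$. Let $h_r$ be the solution with data $f_r=(1-\dist(\cdot,B(\xi_0,r))/r)_+$, and put
\[
\phi(r,R)=\sup\{h_r(x):x\in\Omega,\ |x-\xi_0|\ge R\}.
\]
Since $rf_r$ is an atom, $\|\wt N(\nabla h_r)\|_{L^p(\sigma)}\lesssim r^\beta$. By Ahlfors regularity there is $K_0\ge2$ such that $E$ meets $B(\xi_0,K_0R)\setminus B(\xi_0,R)$ whenever $R\le d_E/K_0$.

Let $4r\le R\le d_E/K_0$. By the maximum principle, $\phi(r,R)$ is the supremum of $h_r$ over $|x-\xi_0|=R$. From such a point $x$, move towards $E$ along a path of length $O(R)$ inside the annulus above. Stop at the first point $y$ with $\delta(y)\le R/10$. Harnack's inequality gives $h_r(x)\lesssim h_r(y)$. The ball $B(\hat y,3R/8)$ lies in $V_R=B(\xi_0,2K_0R)\setminus B(\xi_0,R/2)$, where $f_r=0$. Applying Lemma \ref{lem:osc} to $B(\hat y,R/8)$, we get
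\[
\phi(r,R)\le C\epsilon^{\alpha_0}\phi(r,R/2)+C_\epsilon R^{-\beta}\|\wt N(\nabla h_r)\|_{L^p(\sigma|_{V_R})}.
\]
Put $b_k=2^{k\beta}\phi(r,2^kr)$ and fix $\epsilon$ with $(C2^\beta\epsilon^{\alpha_0})^p\le1/2$. Take $p$-th powers and sum over $R=2^kr$. Since the annuli $V_R$ have bounded overlap and $b_1\le2^\beta$,
\begin{equation}\label{eq:bk}
\sum_{k=2}^Kb_k^p\le C\qquad\text{whenever }2^Kr\le d_E/K_0.
\end{equation}

Next let $2r\le\rho\le R\le d_E$. By Bourgain's estimate, $h_{2\rho}\gtrsim1$ on $\Omega\cap\partial B(\xi_0,\rho)$. The maximum principle outside that ball gives
\[
\phi(r,R)\le C_1\phi(r,\rho)\,\phi(2\rho,R).
\]
By \eqref{eq:bk}, we can fix $K$, independent of $\xi_0$ and $r$, so that some $k\in[2,K]$ has $C_1b_k\le2^{-\beta-1}$. If $2^Kr\le R/K_0$, we take $\rho=2^kr$ and $r'=2\rho$ to obtain
\[
\phi(r,R)\le\tfrac12(r/r')^\beta\phi(r',R)\le(r/r')^{\beta+\frac1{K+1}}\phi(r',R).
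\]
Iterating until $r'\approx R$ yields $\phi(r,R)\lesssim(r/R)^{\beta+1/(K+1)}$. As $\omega^x(B(\xi_0,r))\le h_r(x)$, Lemma \ref{lem:decay} gives $n-1+\alpha_*>\beta$. This is the inequality $p>p_-$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:range}}
Clearly (d) implies (a), and each of (a) and (b) implies (c) by Chebyshev's inequality. Assume (c) from now on.

\subsubsection*{The weak type estimate and \eqref{eq:rellich}}
Use Lemma \ref{lem:atoms} with $p=1$ and Proposition \ref{prop:global} with $q=1$. Summing the measures $\lambda_i2^{-j(n+\alpha)}\mu_j$ over all atoms and all $j$, we obtain a measure $\mu_f$ with
\[
D_f(\xi,\rho)\le\frac{\mu_f(B(\xi,9\rho))}{\sigma(B(\xi,\rho))},\qquad\|\mu_f\|_1\lesssim\|f\|_{1,1}.
\]
Therefore
\begin{equation}\label{eq:weak}
\|Tf\|_{L^{1,\infty}(\sigma)}\lesssim\|f\|_{1,1},
\end{equation}
which implies (b). By Fubini's theorem, for $t<d_E$,
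\[
\frac1t\int_{\{\delta<t\}}|\nabla u_f|\,dx\lesssim\int D_f(\xi,2t)\,d\sigma(\xi)\lesssim\|f\|_{1,1}.
\]
The integral in \eqref{eq:rellich} does not change if $h$ is replaced by $h\,(1-\delta/t)_+$. Letting $t\to0$ proves \eqref{eq:rellich}.

\subsubsection*{Solvability for $p_-<p<1$}
Choose $\alpha<\alpha_*$ with $p(n+\alpha)>n$, and take $q=1$. By \eqref{eq:global}, $Ta\lesssim2^{-j(n+\alpha)}\MM\mu_j$ on $E_j$. Kolmogorov's inequality gives
\[
\int(Ta)^p\,d\sigma\lesssim\sum_j2^{-jp(n+\alpha)}(2^jr)^n\lesssim\sigma(B).
\]
By Lemma \ref{lem:atoms}, $\|Tf\|_p^p\le\sum\lambda_i^p\|Ta_i\|_p^p\lesssim\|f\|_{1,p}^p$.

\subsubsection*{Solvability for $1\le p<p_+$}
Choose an admissible $q>p$. We use a duality argument familiar from weighted Hardy spaces \cite{ST}. Given $0\le\phi\in L^{p'}(\sigma)$, let $\phi_*=(\MM(\phi^{q'}))^{1/q'}$. For an atom $a$,
\[
\int Ta\,\phi\,d\sigma\lesssim\sum_j2^{-j(n+\alpha)}\|\mu_j\|_q\|\phi\chi_{E_j}\|_{q'}\lesssim\sum_j2^{-j\alpha}r^n\inf_{B\cap E}\phi_*\lesssim\int_B\phi_*\,d\sigma.
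\]
Since $q'<p'$, Lemma \ref{lem:atoms} gives
\[
\int Tf\,\phi\,d\sigma\lesssim\int\Big(\sum_i\lambda_i\chi_{B_i}\Big)\phi_*\,d\sigma\lesssim\|f\|_{1,p}\|\phi\|_{p'}.
\]

\subsubsection*{No other exponents}
Let $p\in\II(\LL)$. If $p<1$, then $p>p_-$ by Proposition \ref{prop:lower}. If $p=1$, then $(D_{q'}^{\LL^*})$ is solvable for some $q>1$ by \cite[Theorem 1.5]{GMT}, so $p<p_+$. If $p>1$, then $(D_{p'}^{\LL^*})$ is solvable by \cite[Theorem A.2]{MT}. This property is equivalent to a weak reverse H\"older inequality with exponent $p$ for $\omega_*$ (see \cite[Theorem 9.2]{MT} and \cite[Section 2]{MPT}). By Gehring's lemma it persists for some larger exponent, so again $p<p_+$. This proves (d). \qed

\section{The Rellich inequality implies uniform rectifiability}\label{sec:UR}

\subsection{Cubes without invariance}
We say that $(\xi,r)\in E\times(0,d_E)$ is \emph{$\epsilon$-good} if there is a union $\Pi$ of $n$-planes such that
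\[
\dist(y,\Pi)\le\epsilon r\ \text{ on }E\cap B(\xi,r),\qquad\dist(y,E)\le\epsilon r\ \text{ on }\Pi\cap B(\xi,r).
\]
A set of pairs is \emph{Carleson} if its intersection with each $B(\xi,t)\times(0,t)$ has $d\sigma\,dr/r$-measure at most $Ct^n$. We use the BAUP criterion of David and Semmes \cite[Part II, Proposition 3.18]{DS}: if for every $\epsilon>0$ the pairs that are not $\epsilon$-good form a Carleson set, then $E$ is uniformly rectifiable.

\begin{lemma}\label{lem:active}
For each $\epsilon>0$ there is $K$ with the following property. If $(\xi,r)$ is not $\epsilon$-good, there are orthonormal vectors $e_1,e_2$ and functions $\psi_1,\psi_2\in C_c^\infty(B(\xi,2r))$ with
\[
|\nabla\psi_i|+r|\nabla^2\psi_i|\le K,\qquad r^{-n}\int\nabla\psi_i\,d\sigma=e_i.
\]
\end{lemma}

\begin{proof}
Suppose that this fails with $K=k$ for a pair $(\xi_k,r_k)$. Rescale $B(\xi_k,r_k)$ to the unit ball. Along a subsequence, the rescaled measures $\sigma_k$ converge weakly to some $\sigma_\infty$. By Ahlfors regularity, the supports converge locally in the Hausdorff sense.

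Consider the linear map $\psi\mapsto\int\nabla\psi\,d\sigma_\infty$ on $C_c^\infty(B(0,2))$. If two functions had independent images, their images under $\sigma_k$ would be uniformly independent for large $k$. The Gram-Schmidt process would then produce $\psi_1,\psi_2$ with a fixed $K$, a contradiction.

So the map has rank at most one, and there is an $n$-dimensional subspace $V$ with $\partial_v\sigma_\infty=0$ in $B(0,2)$ for all $v\in V$. In that ball, $\supp\sigma_\infty$ is a union of translates of $V$. Hence $(\xi_k,r_k)$ is $\epsilon$-good for large $k$, again a contradiction.
\end{proof}

Assume that $E$ is not uniformly rectifiable. Then for some $\epsilon$ the pairs that are not $\epsilon$-good do not form a Carleson set, even after we discard those with $r>cd_E$. By the one-third trick, there are finitely many dyadic lattices of half-open cubes in $\R^{n+1}$ such that every ball lies in a cube of comparable size from one of them.

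Let $J$ be a large integer and $\theta=1/J$. Sort the pairs into finitely many classes according to the lattice and to the value of $(e_1,e_2)$ up to an error $\theta$. One class is not Carleson. We thus obtain orthonormal vectors $e_1,e_2$ and a family $\mathcal B$ of cubes from one lattice with the following properties, where $c$ and $K\geq1$ do not depend on $J$.
\begin{enumerate}
\item[(B1)] Each $Q\in\mathcal B$ has side length $\ell(Q)\le d_E$ and contains a ball $B_Q$ centered on $E$ of radius $c\ell(Q)$. Hence $\sigma(Q)\approx\ell(Q)^n$.
\item[(B2)] For $Q\in\mathcal B$ and $e\in\{e_1,e_2\}$ there is a smooth $\psi_Q^e$, supported in the interior of $Q$, with
\[
|\nabla\psi_Q^e|+\ell(Q)|\nabla^2\psi_Q^e|\le K,\qquad\Big|\fint_Q\nabla\psi_Q^e\,d\sigma-e\Big|\le\theta.
\]
\item[(B3)] $\sup_{R\in\mathcal B}\sigma(R)^{-1}\sum_{Q\in\mathcal B,\,Q\subset R}\sigma(Q)=\infty$.
\end{enumerate}

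Fix an integer $M\ge16K^2\theta^{-3}$, and then an integer $m$ such that $2^{-m}K$ is much smaller than $\theta^2$. For $R\in\mathcal B$, let $\mathcal F_0(R)=\{R\}$. Let $\mathcal F_{k+1}(R)$ consist of the maximal cubes of $\mathcal B$ strictly contained in a cube of $\mathcal F_k(R)$. If for some $k$ we had $\sigma(\bigcup\mathcal F_k(R))\le\frac34\sigma(R)$ for all $R\in\mathcal B$, the supremum in (B3) would be at most $4k$.

So there are $R_0\in\mathcal B$ and a finite subfamily of $\mathcal F_{mJ(M+1)}(R_0)$ of total measure greater than $\frac34\sigma(R_0)$. For $0\le k\le J(M+1)$, let $\GG_k$ be the family of cubes of $\mathcal F_{mk}(R_0)$ that contain a cube of this subfamily. Each cube of $\GG_{k+1}$ lies in a cube of $\GG_k$ whose side is at least $2^m$ times larger.

\subsection{Data with large energy}

\begin{lemma}\label{lem:carrier}
Let $B$ be centered on $E$ with radius $\rho\le d_E$, and let $0<s\le\rho/4$. There are $e\in\{e_1,e_2\}$, $\varphi\in C_c^\infty(B)$ and $b:\R^{n+1}\to[-1,1]$ such that
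\[
|\varphi|\le s,\qquad\Lip b\lesssim\frac1s,\qquad|\nabla\varphi-be|\lesssim\frac s\rho,\qquad\int_\Omega|\nabla u_\varphi|^2\gtrsim s\rho^n.
\]
\end{lemma}

\begin{proof}
Take $\chi\in C_c^\infty(B)$ with $0\le\chi\le1$, $\chi=1$ on $\frac12B$ and $|\nabla\chi|\lesssim1/\rho$. The four functions
\[
\varphi(x)=s\chi(x)\sin(e\cdot x/s+\tau),\qquad e\in\{e_1,e_2\},\quad\tau\in\{0,\pi/2\},
\]
have the first three properties, with $b=\chi\cos(e\cdot x/s+\tau)$. There are at least $c(\rho/s)^n$ disjoint balls $B(\zeta,s)$ with $\zeta\in E\cap\frac14B$. So it suffices to show that, for each such ball, one of the four functions satisfies $\int_{B(\zeta,s)}|\nabla u_\varphi|^2\gtrsim s^{n+1}$.

Let $B(x_0,c_0s)\subset\Omega\cap B(\zeta,s/10)$ be a corkscrew ball and put $\zeta_1=\hat x_0$. Let $P$ be the orthogonal projection onto $\operatorname{span}(e_1,e_2)$, and consider the tube $V=\{x:|P(x-\zeta_1)|<3c_1s\}$. Its axis has dimension $n-1$, so $\sigma(V\cap B(\zeta,s))\lesssim c_1s^n$. For a small fixed $c_1$, there are therefore points $z\in E\cap B(\zeta,s/10)$ and $x_1\in B(x_0,c_0s/2)$ outside $V$. As the axis has codimension two, they are joined by a path of length $O(s)$ in $B(\zeta_1,3s/10)\setminus V$.

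Let $\kappa<\min(c_1,c_0/2)$ be small. Let $y_2$ be the first point on this path from $x_1$ with $\delta(y_2)=\kappa s$, and put $\zeta_2=\hat y_2$. Then $|P(\zeta_2-\zeta_1)|\ge2c_1s$ and $|\zeta_2-\zeta_1|\le s$. Hence one of the four functions has $|\varphi(\zeta_1)-\varphi(\zeta_2)|\ge c_2s$, with $c_2$ independent of $\kappa$.

Let $y_1\in[\zeta_1,x_0]$ satisfy $\delta(y_1)=\kappa s$. By \eqref{eq:osc} with radii $2\kappa s$ and $\sqrt\kappa\,s$,
\[
|u_\varphi(y_i)-\varphi(\zeta_i)|\le C\kappa^{\alpha_0/2}s\le c_2s/3,
\]
once $\kappa$ is fixed small enough. Thus $|u_\varphi(y_1)-u_\varphi(y_2)|\ge c_2s/3$. The points $y_1,y_2$ are joined in $\Omega\cap B(\zeta,s/2)\cap\{\delta\ge\kappa s\}$ by a path of length $O(s)$. Interior estimates along it give the required lower bound.
\end{proof}

We now correct this function so that it becomes almost constant on most cubes of a later generation.

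\begin{lemma}\label{lem:block}
Let $R\in\GG_k$ with $k\le(J-1)(M+1)$, and put $s_R=\theta\ell(R)$. There is a smooth $f_R$, supported in the interior of $R$, and a division of the cubes of $\GG_{k+M+1}$ inside $R$ into \emph{flat} and \emph{non-flat} ones, such that:
\begin{enumerate}
\item[(i)] $|f_R|\le2s_R$, $|\nabla f_R|\le C$, and $\int_\Omega|\nabla u_{f_R}|^2\ge C^{-1}s_R\,\sigma(R)$;
\item[(ii)] $|\nabla f_R|\le C\theta$ at every point of every flat cube;
\item[(iii)] the non-flat cubes have total measure at most $\theta\sigma(R)/4$.
\end{enumerate}
The constant $C$ is independent of $J$, provided $J$ is large.
\end{lemma}

\begin{proof}
Take $\varphi,b,e$ from Lemma \ref{lem:carrier} for $B_R$ and $s_R$. Write $\psi_Q=\psi_Q^e$, and let $b_Q$ be the value of $b$ at the center of $Q$. All cubes below are contained in $R$. For $1\le j\le M$, define
\[
X_j(x)=b_Q\Big(\nabla\psi_Q(x)-\fint_Q\nabla\psi_Q\,d\sigma\Big)\quad\text{for }x\in Q\in\GG_{k+j},
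\]
and $X_j=0$ elsewhere.

On the probability space $(R,\sigma/\sigma(R))$, let $\mathcal A_j$ be the algebra generated by $\GG_{k+1},\dots,\GG_{k+j}$, and set $Y_j=\mathbb E(X_j\mid\mathcal A_{j+1})$. Then $\mathbb E(Y_j\mid\mathcal A_j)=0$ and $|Y_j|\le2K$. We regard $Y_j$ as a constant on each Euclidean cube $P\in\GG_{k+j+1}$. By (B2) and the choice of $m$,
\begin{equation}\label{eq:frozen}
|X_j-Y_j|\le\theta\ \text{ on }P\in\GG_{k+j+1},\qquad|b-b_Q|\le\theta\ \text{ on }Q\in\GG_{k+j}.
\end{equation}
Call $P\in\GG_{k+M+1}$ flat if
\[
\max_{j\le M}\Big|\frac1M\sum_{i\le j}Y_i\Big|\le\theta\quad\text{on }P.
\]
By the Kolmogorov-Doob maximal inequality, the non-flat cubes have total probability at most $4K^2/(M\theta^2)\le\theta/4$. This is (iii).

Let $\mathcal S$ be the family of cubes in $\GG_{k+1}\cup\dots\cup\GG_{k+M}$ that contain a flat cube, and define
\[
h=\frac1M\sum_{Q\in\mathcal S}b_Q\psi_Q,\qquad f_R=\varphi-h.
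\]
A point $x$ of a flat cube lies in $M$ cubes $Q_1\supset\dots\supset Q_M$ of $\mathcal S$. By (B2) and \eqref{eq:frozen},
\[
\nabla h(x)=\frac1M\sum_{j=1}^M\Big(b_{Q_j}\fint_{Q_j}\nabla\psi_{Q_j}\,d\sigma+X_j(x)\Big)=b(x)e+O(\theta).
\]
This proves (ii).

For an arbitrary $x$, let $Q_1\supset\dots\supset Q_j$ be the cubes of $\mathcal S$ containing it. The functions $Y_1,\dots,Y_{j-1}$ are constant on $Q_j$, and $Q_j$ contains a flat cube. The same computation for the first $j-1$ terms gives
\[
|\nabla h(x)|\le(1+\theta)+2\theta+K/M\le5.
\]
Hence $|\nabla f_R|\le C$. Moreover, $|h|\le CK2^{-m}\ell(R)\le s_R$, and
\[
\int|\nabla h|^2\,dx\le25\sum_{Q\in\GG_{k+1}}\ell(Q)^{n+1}\lesssim2^{-m}\ell(R)\sigma(R)\le\theta s_R\,\sigma(R).
\]
By \eqref{eq:energy}, subtracting $h$ preserves the energy lower bound of Lemma \ref{lem:carrier} when $\theta$ is small.
\end{proof}

\subsection{Proof of Theorem \ref{thm:UR}}
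Assume \eqref{eq:rellich}, and suppose that $E$ is not uniformly rectifiable. Let $\mathcal R_0=\{R_0\}$, and let $\mathcal R_{i+1}$ consist of the flat cubes of all $R\in\mathcal R_i$. Put $\mathcal R=\mathcal R_0\cup\dots\cup\mathcal R_{J-1}$. By (iii), each step discards measure at most $\theta\sigma(R_0)/4$. Since the last family $\GG_{J(M+1)}$ covers three quarters of $R_0$, each $\mathcal R_i$ covers at least half of it. Therefore
\begin{equation}\label{eq:tower}
\sum_{R\in\mathcal R}\sigma(R)\ge\tfrac J2\sigma(R_0).
\end{equation}

Each point lies in at most $J$ cubes of $\mathcal R$. It lies in a flat cube of each of them, except perhaps the smallest. By (i) and (ii), $\sum_R|\nabla f_R|\le C+CJ\theta\le2C$ on $\R^{n+1}$. Thus, for any choice of signs, $F=\sum_R\varepsilon_Rf_R$ is $2C$-Lipschitz and supported in $R_0$. In particular, $\|F\|_{1,1}\lesssim\sigma(R_0)$.

By \eqref{eq:rellich}, the functional $h\mapsto\int_\Omega A\nabla u_f\cdot\nabla h$ is given by a signed measure $\partial_\nu u_f$ on $E$ with total variation at most $C\|f\|_{1,1}$. By \eqref{eq:energy} and (i),
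\[
s_R\,\sigma(R)\lesssim\int f_R\,d(\partial_\nu u_{f_R})\le2s_R\,|\partial_\nu u_{f_R}|(R).
\]
Write $\partial_\nu u_{f_R}=k_R\,\mu$ with a common positive measure $\mu$, and choose the signs independently at random. By \eqref{eq:tower} and the Cauchy-Schwarz and Khintchine inequalities,
\begin{align*}
J\sigma(R_0)\lesssim\int\sum_R\chi_R|k_R|\,d\mu&\le\sqrt J\int\Big(\sum_Rk_R^2\Big)^{1/2}d\mu\\
&\lesssim\sqrt J\;\mathbb E\,|\partial_\nu u_F|(E)\lesssim\sqrt J\,\sigma(R_0).
\end{align*}
The constants do not depend on $J$, so this is impossible for large $J$. \qed

\section{Extrapolation from below the endpoint}\label{sec:john}

In this section we prove Theorem \ref{thm:john}. We know that \eqref{eq:weak} holds and that $E$ is uniformly rectifiable. It remains to show that $p_+>1$; the last assertion of the theorem then follows from Theorem \ref{thm:range}.

\subsection{Reduction to a chord-arc subdomain}
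We use two known results.

The first is the criterion of Bennewitz and Lewis, as stated in \cite[Lemma 3.2]{HL} and \cite[Section 5]{GMT}. Suppose that there are $\eta,c>0$ such that $\omega_*^{x_0}(Z)\ge c$ whenever $\delta(x_0)<d_E$ and $Z$ is a Borel subset of $\Delta=E\cap B(\hat x_0,10\delta(x_0))$ with $\sigma(Z)\ge(1-\eta)\sigma(\Delta)$. Then $\omega_*$ is in weak-$\mathcal A_\infty$, and consequently $p_+>1$.

The second is part of \cite[Theorem 1.1]{AHMMT}. Suppose that $E$ is uniformly rectifiable and the weak local John condition holds. Then each $x\in\Omega$ with $\delta(x)<d_E$ lies in a chord-arc domain $\Omega'\subset\Omega$, with uniform constants, such that
\[
\dist(x,\partial\Omega')\approx\diam\Omega'\approx\delta(x),\qquad\sigma(E\cap\partial\Omega')\gtrsim\delta(x)^n.
\]

Given $x_0$ and $Z$, take $x\in[\hat x_0,x_0]$ with $\delta(x)$ a small fixed multiple of $\delta(x_0)$, so that $E\cap\partial\Omega'\subset\Delta$. Rescale so that $\delta(x)=1$. If $\eta$ is small, $Z\cap\partial\Omega'$ contains a compact set $H$ with $\sigma(H)\gtrsim1$. Let $\omega'$ be the $\LL^*$-elliptic measure of $\Omega'$ with pole $x$. By Harnack's inequality and the maximum principle, $\omega_*^{x_0}(Z)\gtrsim\omega'(H)$. So it suffices to prove that
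\begin{equation}\label{eq:goal}
\omega'(H)\gtrsim1.
\end{equation}

Let $\sigma'=\mathcal H^n|_{\partial\Omega'}$, and let $g=G_{\Omega'}(\cdot,x)$, which solves $\LL g=0$ away from $x$. By the standard estimates in NTA domains \cite{K,KKPT}, $\omega'$ is doubling and
\begin{equation}\label{eq:cfms}
\sup_{B(\zeta,r)\cap\Omega'}g\approx r^{1-n}\omega'(B(\zeta,r)),\qquad\zeta\in\partial\Omega',\quad0<r\le c.
\end{equation}
Take a David-Christ lattice of dyadic cubes on $\partial\Omega'$, with $\diam Q\le\ell(Q)$, and put $\vartheta(Q)=\omega'(Q)/\sigma'(Q)$. Choose a cube $R_0$, of small fixed side length, with $\sigma'(H\cap R_0)\ge c_1$ for some $c_1\approx1$. By doubling, $\vartheta(R_0)\approx1$.

\subsection{The stopping time}
Fix a small dyadic length $\ell_0<\ell(R_0)$ and a large $\Lambda$. Let $R\subset R_0$ be a cube that meets $H$ and has $\ell(R)>\ell_0$. Let $\Stop(R)$ consist of the maximal cubes $P\subsetneq R$ satisfying one of the following:
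\begin{enumerate}
\item[(1)] $P\cap H=\varnothing$ or $\ell(P)=\ell_0$;
\item[(2)] $\vartheta(P)>\Lambda\vartheta(R)$;
\item[(3)] $\vartheta(P)<\vartheta(R)/2$.
\end{enumerate}
These cubes partition $R$. The parent of each $P\in\Stop(R)$ meets $H$, and
\begin{equation}\label{eq:ratio}
c\,\vartheta(R)\le\vartheta(P)\le C\Lambda\,\vartheta(R).
\end{equation}
Let $\Next(R)$ be the family of stopping cubes that satisfy (3) but not (1), and let $\End(R)=\Stop(R)\setminus\Next(R)$. Let $\Top$ be the smallest family that contains $R_0$ and contains $\Next(R)$ whenever it contains $R$. It is finite, and the cubes of all the families $\End(R)$, $R\in\Top$, partition $R_0$.

\begin{lemma}\label{lem:packing}
The sum $S=\sum_{R\in\Top}\sigma'(R)$ satisfies $S\lesssim(\log\Lambda)^2$, uniformly in $\ell_0$.
\end{lemma}

\begin{proof}
Define $v$ on $R_0$ by $v=\vartheta(P)/\vartheta(R)$ on $P\in\End(R)$. The cubes of $\Next(R)$ carry at most half of $\omega'(R)$. So the integral of $v$ over the cubes of $\End(R)$ is at least $\sigma'(R)/2$, and
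\begin{equation}\label{eq:S}
S\le2\int v\,d\sigma',\qquad v\le C\Lambda.
\end{equation}

Fix $\varphi\in C_c^\infty(B(0,4))$ with $0\le\varphi\le1$ and $\varphi=1$ on $B(0,3)$. For $R\in\Top$, pick $\zeta_R\in R\cap H$ and set
\[
f_R=\ell(R)\,\varphi\Big(\frac{\cdot-\zeta_R}{\ell(R)}\Big),\qquad w_R=\ell(R)-u_{f_R}\ge0,
\]
where $u_{f_R}$ is the solution in $\Omega$. By \eqref{eq:green2}, there is a fixed $K$ such that $w_R\ge\ell(R)/2$ on $\Omega\cap\partial B(\zeta_R,K\ell(R))$. We take $\ell(R_0)$ small enough for \eqref{eq:cfms} to apply to these balls. The maximum principle then gives
\[
g\lesssim\vartheta(R)\,w_R\quad\text{in }\Omega'\cap B(\zeta_R,K\ell(R)).
\]
For $P\in\End(R)$, pick $\xi_P\in H$ in the parent of $P$. Since $w_R$ vanishes on $E\cap B(\xi_P,2\ell(P))$, the estimates \eqref{eq:vanish} and \eqref{eq:cfms} give
\begin{equation}\label{eq:lowerD}
D_{f_R}(\xi_P,2\ell(P))\gtrsim\vartheta(P)/\vartheta(R).
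\end{equation}

Let $F=\sum_{R\in\Top}\varepsilon_Rf_R$, with independent random signs. It is bounded by a constant and supported in a ball $B_*$ of radius $O(1)$. The supports of the $f_R$ of any one generation have bounded overlap. To estimate $F(\xi)-F(\zeta)$, use Taylor's formula for the terms with $\ell(R)>|\xi-\zeta|$ and the bound $|f_R|\le\ell(R)$ for the others. This shows that
\[
C\chi_{B_*}+\max_j\Big|\sum_{\ell(R)\ge2^{-j}}\varepsilon_R\nabla f_R\Big|
\]
is a \haj\ gradient of $F$ on $E$. By Doob's inequality and Cauchy-Schwarz, and since $S\geq\sigma'(R_0)\approx1$,
\begin{equation}\label{eq:random}
\mathbb E\|F\|_{1,1}\lesssim1+\int_{B_*}\Big(\sum_R|\nabla f_R|^2\Big)^{1/2}d\sigma\lesssim S^{1/2}.
\end{equation}

The map $f\mapsto D_f(\xi,\rho)$ is a seminorm. By flipping the single sign $\varepsilon_R$, we see that for each $P\in\End(R)$ the event
\[
D_F(\xi_P,2\ell(P))\ge D_{f_R}(\xi_P,2\ell(P))
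\]
has probability at least $1/2$. When it occurs, \eqref{eq:lowerD} gives $TF\gtrsim v|_P$ on $E\cap B(\xi_P,3\ell(P))$, and this ball contains $P$. By the Vitali covering lemma and the Ahlfors regularity of $\sigma$ and $\sigma'$, the cubes $P$ with $v|_P>t$ for which the event occurs have total measure at most $C\sigma(\{TF>ct\})$. Taking expectations and using \eqref{eq:weak} and \eqref{eq:random}, we get
\[
\sigma'(\{v>t\})\lesssim S^{1/2}/t.
\]
Integrating over $1<t<C\Lambda$ and using \eqref{eq:S} gives $S\lesssim1+S^{1/2}\log\Lambda$. Since $S$ is finite, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:john}}
The cubes of $\Stop(R)$ satisfying (2) have total $\sigma'$-measure at most $\sigma'(R)/\Lambda$. Summing over $R\in\Top$ gives at most $C(\log\Lambda)^2/\Lambda$. Fix $\Lambda$ so that this is less than $c_1/4$. The points lying in more than $k$ cubes of $\Top$ have measure at most $S/k$. Fix $k$ so that this is also less than $c_1/4$.

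The remaining points of $H\cap R_0$ have measure at least $c_1/2$. Each of them lies in a cube $P\in\End(R)$ that meets $H$ and fails (2), and therefore has $\ell(P)=\ell_0$. By \eqref{eq:ratio}, $\vartheta(P)\ge c^k\vartheta(R_0)$. Hence the closed $\ell_0$-neighborhood of $H$ has $\omega'$-measure at least $c^k\vartheta(R_0)c_1/2$. This bound is independent of $\ell_0$ and $H$ is compact, so letting $\ell_0\to0$ proves \eqref{eq:goal}. \qed

\section{A counterexample in the half-space}\label{sec:example}

\begin{proof}[Proof of Proposition \ref{prop:example}]
Write points of $\R^{n+1}_+$ as $(x,t)$. Let $\phi$ be smooth, with $\phi(s)=s$ on $[0,1]$ and $\phi=0$ on $[2,\infty)$. For small $\epsilon>0$, define
\[
U(x,t)=x_1+\epsilon\sum_{j\ge0}2^{-j}\sin(2^jx_1)\,\phi(2^jt),\qquad
a(x,t)=\frac{1+\epsilon\sum_{j\ge0}\cos(2^jx_1)\,\phi''(2^jt)}{1+\epsilon\sum_{j\ge0}\cos(2^jx_1)\,\phi(2^jt)}.
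\]
The sums are locally finite, and $\sum_j(|\phi(2^jt)|+|\phi''(2^jt)|)\le C$. So $a$ is smooth and $|a-1|\lesssim\epsilon$. The denominator of $a$ is $\partial_1U$, and hence
\[
\partial_1(a\,\partial_1U)=-\epsilon\sum_{j\geq0}2^j\sin(2^jx_1)\,\phi''(2^jt)=-\partial_t^2U.
\]
Thus $\LL U=0$ for $A=\operatorname{diag}(a,1,\dots,1)$. Also, $U$ extends continuously to the boundary with $U(x,0)=x_1$.

The operator $\LL=\LL^*$ has block form, and $t$ is a positive solution vanishing on the boundary. For such operators the Dirichlet problem is solvable in every $L^q$ with $1<q<\infty$; see \cite[Theorem 2.5]{DP}.

Take $f\in C_c^\infty(\R^n)$ with $f(x)=x_1$ for $|x|<100$. The solution $w=U-u_f$ vanishes on that part of the boundary. By the comparison principle, $|w|\lesssim t$ in $B(0,10)\cap\R^{n+1}_+$. By Caccioppoli's inequality, the $L^2$ averages of $\nabla w$ over the balls $B_k(x)=B((x,2^{-k}),2^{-k-2})$ are bounded for $|x|<1$ and $k\ge0$. On the other hand,
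\[
\partial_tU=\epsilon\sum_{j=0}^k\sin(2^jx_1)+O(1)\quad\text{on }B_k(x).
\]
The partial sums of this lacunary series are unbounded for almost every $x_1$, because its coefficients are not square summable \cite[Chapter V]{Z}. Hence $\wt N(\nabla u_f)=\infty$ almost everywhere in $\{|x|<1\}$, and $(R_p^\LL)$ fails for every $p>0$.
\end{proof}

\end{document}
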